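\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[vlined,ruled]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}
\DontPrintSemicolon
\setlist[enumerate]{label=(\roman*),itemsep=1pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\spn}{span}

\title{Optimal Competitiveness for Random Assignment Matroid Secretary\\ in Adversarial Order with a Sample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Random-Assignment Matroid Secretary Problem (RA-MSP), adversarially chosen weights are distributed at random over the elements of a matroid, and a heavy independent set has to be selected online. Santiago, Sergeev, and Zenklusen showed that a constant competitive ratio is possible for an unknown matroid, even if an adversary orders all elements outside an initial random sample. Their constant exceeds $10^{23}$. The recent optimal algorithm for the Matroid Secretary Problem does not cover this setting, since it needs all arrivals to be in random order.

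We determine the optimal ratio in this setting. It is $\ee$, and it is attained by a simple exchange rule that knows nothing about the matroid. The adversary may adapt to every weight revealed so far. For each ground set size $n$, the best guarantee is exactly the success probability of the classical secretary problem with $n$ candidates. We also consider an adversary that sees all weights and random bits in advance. Here we obtain the ratio $3\sqrt3<5.2$, while no ratio below $4$ is possible. Both analyses reduce an arbitrary matroid, without loss, to a mixture of uniform matroids.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the Matroid Secretary Problem (MSP) of Babaioff, Immorlica, and Kleinberg~\cite{BIK07}, the $n$ elements of a matroid $\M=(N,\I)$ arrive in uniformly random order. Each shows a nonnegative weight and must be selected or rejected on the spot, and the selected set must stay independent. An algorithm is \emph{$\alpha$-competitive} if its expected weight is at least a $1/\alpha$ fraction of the expected offline optimum. Rank one corresponds to the classical secretary problem. There, skipping $s$ elements and then taking the first one that beats them all finds the heaviest element with probability
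\[
c_n(s)\coloneqq\frac sn\sum_{t=s}^{n-1}\frac1t\quad(1\le s\le n),\qquad c_n(0)\coloneqq\frac1n .
\]
We write $c_n\coloneqq\max_s c_n(s)$. This value is larger than $1/\ee$ and tends to $1/\ee$.

The conjecture that MSP admits a constant ratio was recently proved by Singla~\cite{Sin26}, and Huang~\cite{Hua26} obtained the optimal ratio $\ee$; see also the merged paper~\cite{ABHHMS26}. Neither algorithm needs the matroid in advance. The finite-size guarantee $c_n$ is known for linear matroids~\cite{ABHM26,BDLSV26}. All these results use that the entire arrival order is random.

Much less is known when an adversary controls the order. This question has been studied in particular for \emph{Random-Assignment MSP} (RA-MSP), where an adversarial list of $n$ weights is matched to the elements uniformly at random. For a known matroid, Soto~\cite{Sot13} gave a constant ratio in random order, and Oveis Gharan and Vondr\'ak~\cite{OV13} gave one in adversarial order. The latter authors also ruled out a constant ratio for an unknown matroid in adversarial order. Santiago, Sergeev, and Zenklusen~\cite{SSZ23} overcame this barrier with a random sample. They proved that RA-MSP on an unknown matroid admits a constant ratio in \emph{adversarial order with a sample}: the algorithm first inspects a random subset of the elements, none of which it may select, and the others then arrive in adversarial order. Random order is a special case, as the first arrivals can serve as the sample.

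The ratio that results from their analysis, which they did not try to optimize, exceeds $10^{23}$. The only other constant bound we know for all matroids in adversarial order with a sample is $2^{293}$, due to OpenAI~\cite{OAI26}. It is stated for a known matroid, but it allows adversarial weights and an \emph{almighty} adversary, who sees all weights and all random bits before choosing the order.

Our main result settles the setting of~\cite{SSZ23} exactly. There the order is independent of the weights. We allow more generally an \emph{adaptive} adversary, who picks each arrival knowing the sample and all weights revealed so far. Our algorithms are \emph{ordinal}, meaning that they only compare weights, and they query independence only for sets of revealed elements.

\begin{theorem}\label{thm:main}
For RA-MSP on an unknown matroid in adversarial order with a sample, there is an efficient ordinal algorithm with the following guarantees against every adaptive adversary.
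\begin{enumerate}
\item\label{it:size} If the sample is a uniformly random set of $s$ elements, it obtains at least a $c_n(s)$ fraction of the expected optimum.
\item\label{it:rate} If each element is sampled independently with probability $p\in(0,1)$, it obtains at least a $p\ln(1/p)$ fraction. For $p=1/\ee$ it is thus $\ee$-competitive, without knowing even $n$.
\end{enumerate}
For every $n$, no algorithm guarantees a fraction larger than $c_n$, even for a known matroid in random order.
\end{theorem}

In the special case of random order, the ratio $\ee$ also follows from~\cite{Hua26}, and only the finite-size guarantee for all matroids is new. The algorithm behind Theorem~\ref{thm:main} is a familiar one, and our contribution is its analysis. It extends the ``optimistic'' algorithm for uniform matroids of Babaioff, Immorlica, Kempe, and Kleinberg~\cite{BIKK07}. It belongs to the class of greedy rules that Bahrani, Beyhaghi, Singla, and Weinberg~\cite{BBSW21} showed to have no constant ratio for adversarial weights, even in random order.

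One may ask whether the unrevealed weights must be hidden from the adversary. For the ratio $\ee$ they must, but showing them costs less than a factor of two.

\begin{theorem}\label{thm:almighty}
For RA-MSP on an unknown matroid in adversarial order with a sample, there is an efficient ordinal algorithm that is $3\sqrt3$-competitive against an almighty adversary and does not need to know $n$. No algorithm has a ratio below $4$ against this adversary.
\end{theorem}

We do not close the gap between $4$ and $3\sqrt3$. The lower bound of $4$ also holds for adversarial weights, so the random assignment cannot be dropped from Theorem~\ref{thm:main}. Whether the ratio $4$ is attainable for adversarial weights remains open.

\paragraph{Organization of the Paper}
Section~\ref{sec:model} makes the model precise and recalls how it was approached before. Section~\ref{sec:outline} introduces rank profiles, states the ingredients of our proofs, and derives both theorems from them. The two algorithms are analyzed in Sections~\ref{sec:exchange} and~\ref{sec:layers}. Section~\ref{sec:lower} contains the impossibility results. Two calculations that do not involve matroids are deferred to Appendix~\ref{sec:omitted}.

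\section{Random-Assignment MSP with a Sample}\label{sec:model}

Let $r$ be the rank function of $\M$, and let $\spn(X)\coloneqq\{e\in N\colon r(X+e)=r(X)\}$. Loops are allowed. We write $[m]\coloneqq\{1,\dots,m\}$ and $x^+\coloneqq\max\{x,0\}$.

An instance consists of $\M$ and weights $w_1\ge\dots\ge w_n\ge0$. We draw a uniformly random ordering $e_1,\dots,e_n$ of $N$ and give $e_i$ the weight $w_i$. We call $i$ the \emph{index} of $e_i$, and ``heavier'' always means ``of smaller index''. The algorithm can compare the indices of revealed elements; for equal weights this amounts to breaking ties at random. Put
\[
H_m\coloneqq\{e_1,\dots,e_m\},\qquad W_m\coloneqq w_1+\dots+w_m .
\]
For $X\subseteq N$, the greedy algorithm returns the maximum weight basis
\[
\OPT(X)\coloneqq\{e_i\in X\colon e_i\notin\spn(X\cap H_{i-1})\}
\]
of $X$, and $\OPT(X)\cap H_m$ spans $X\cap H_m$ for every $m$. The benchmark is $\E[w(\OPT(N))]$, so the optimum may use sampled elements.

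The sample $S$ is independent of $e_1,\dots,e_n$. The algorithm chooses the distribution of its size $s$, and given its size, $S$ is uniformly random. Independent sampling, as used in~\cite{SSZ23}, is the case of a binomial size. Let
\[
J\coloneqq\{i\in[n]\colon e_i\in S\}.
\]
The conditional distribution of $J$ is the same for every ordering. Hence \emph{$J$ is also independent of $e_1,\dots,e_n$}.

An adaptive adversary knows $\M$, the list of weights, $S$, and the indices of all revealed elements, including the sampled ones. Based on this, it names the next arrival from $N\setminus S$. By conditioning on its random bits we may assume that it is deterministic. Against an almighty adversary, the value of an algorithm is the expectation of the minimum, over all orders of $N\setminus S$, of the selected weight.

Earlier algorithms for RA-MSP are built on densities. For a known matroid, one splits $\M$ into uniformly dense minors and treats each separately~\cite{Sot13,OV13}. In~\cite{SSZ23}, the ranks and densities of these minors are estimated from the sample. Both the splitting and the estimation cost constant factors, so a tight bound calls for a different route.

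\section{Outline of Our Approach}\label{sec:outline}

Our algorithms estimate nothing. Instead, the analysis describes $\M$ by $n$ nonnegative numbers, its \emph{rank profile}. The expected optimum is a linear function of the profile. We bound the value of each algorithm from below by another linear function, and then compare coefficients.

\subsection{Rank Profiles}

\begin{definition}[rank profile]
For $i\in[n]$ let $\gamma_i\coloneqq\Pr[e_i\notin\spn(H_{i-1})]$, and let $\gamma_{n+1}\coloneqq0$. The \emph{rank profile} of $\M$ consists of the numbers $\delta_k\coloneqq\gamma_k-\gamma_{k+1}$ for $k\in[n]$.
\end{definition}

The profile of the uniform matroid of rank $k$ is the $k$-th unit vector. The next lemma says that, as far as the optimum is concerned, every matroid is a mixture of uniform ones.

\begin{lemma}\label{lem:profile}
We have $\delta_k\ge0$ for all $k$. For every fixed $u\in[n]$ and $I\subseteq[n]\setminus\{u\}$,
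\begin{equation}\label{eq:span}
\Pr\big[e_u\notin\spn(\{e_i\colon i\in I\})\big]=\sum_{k>|I|}\delta_k .
\end{equation}
Moreover, $\E[r(H_m)]=\sum_k\delta_k\min\{k,m\}$ and $\E[w(\OPT(N))]=\sum_k\delta_kW_k$.
\end{lemma}
\begin{proof}
By symmetry, the left-hand side of~\eqref{eq:span} equals $\gamma_{|I|+1}$, which proves~\eqref{eq:span}. It cannot increase when $I$ grows, so $\delta_k\ge0$. Finally, $\E[r(H_m)]=\sum_{i\le m}\gamma_i$ and $\E[w(\OPT(N))]=\sum_i\gamma_iw_i$, and we substitute $\gamma_i=\sum_{k\ge i}\delta_k$.
\end{proof}

Since $J$ is independent of the ordering, \eqref{eq:span} remains valid conditionally on $J$, with $u$ and $I$ depending on $J$.

\subsection{Proof Plan for Theorems~\ref{thm:main} and~\ref{thm:almighty} via Rank Profiles}

Our first algorithm starts from $\OPT(S)$ and lets arriving elements evict lighter sampled ones. Two facts drive its analysis. First, every element of $\OPT(S)\setminus\OPT(N)$ gets evicted, whatever the order. Second, the index of the element that evicts it is uniformly distributed over all smaller indices. For a sample of size $s$, define
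\[
\Phi_k(s)\coloneqq\sum_{m=k}^{n-1}\frac{\Pr\big[m+1\in J,\ |J\cap[m]|<k\big]}{m}+\frac{(k-s)^+}{n}.
\]
In Section~\ref{sec:exchange} we turn the two facts into the following bound.

\begin{theorem}\label{thm:exchange}
For a sample of size $s$ and any adaptive adversary, Algorithm~\ref{alg:exchange} returns an independent set $A$ with $\E[w(A)]\ge\sum_k\delta_kW_k\Phi_k(s)$.
\end{theorem}

Rank one is the worst case of this bound, as we verify in Appendix~\ref{sec:omitted}.

\begin{lemma}\label{lem:phi}
For $0\le s\le n$ and $k\in[n]$ we have $\Phi_k(s)\ge c_n(s)$, with equality for $k=1$.
\end{lemma}

The second fact fails against an almighty adversary, who can present light elements first. Our second algorithm therefore commits to a random chain of minors, each with a fixed threshold. Its guarantee involves the following sets of indices. Let $\theta_0<\dots<\theta_s$ be the elements of $J\cup\{n+1\}$. For $0\le a\le\min\{k-1,s\}$, let $U(a,k)$ consist of the $k-a$ largest numbers in $[\theta_a-1]\setminus J$, or of all of them if there are fewer. Let $U_k\coloneqq U(a,k)$ for a uniformly random $a$ in this range. The next two statements are proved in Section~\ref{sec:layers} and Appendix~\ref{sec:omitted}, respectively.

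\begin{theorem}\label{thm:layers}
Against an almighty adversary, Algorithm~\ref{alg:layers} returns an independent set $A$ with $\E[w(A)]\ge\sum_k\delta_k\,\E\big[\sum_{u\in U_k}w_u\big]$.
\end{theorem}

\begin{lemma}\label{lem:count}
If each element is sampled independently with probability $p=1-1/\sqrt3$, then $\E\big[|U_k\cap[\ell]|\big]\ge\ell/(3\sqrt3)$ for all $1\le\ell\le k\le n$.
\end{lemma}

The last ingredient consists of two impossibility results; see Section~\ref{sec:lower}.

\begin{lemma}\label{lem:lower}
Let $\M$ be the uniform matroid of rank one on $n$ elements. No algorithm for RA-MSP, ordinal or not, guarantees a fraction of the optimum larger than
\begin{enumerate}
\item\label{it:lowerRandom} $c_n$ in random order, or
\item\label{it:lowerAlmighty} $\frac14(1+\frac1n)^2$ in adversarial order with a sample against an almighty adversary.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
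Part~\ref{it:size} follows from Theorem~\ref{thm:exchange} and Lemmas~\ref{lem:profile} and~\ref{lem:phi}. For part~\ref{it:rate}, we condition on $|S|$ and apply part~\ref{it:size}. The resulting fraction is
\[
\E[c_n(|S|)]=\E[\Phi_1(|S|)]=\sum_{m=1}^{n-1}\frac{p(1-p)^m}{m}+\frac{(1-p)^n}{n}>\sum_{m=1}^{\infty}\frac{p(1-p)^m}{m}=p\ln\frac1p ,
\]
where the inequality uses $\sum_{m\ge n}p(1-p)^m=(1-p)^n$. The final claim is Lemma~\ref{lem:lower}\ref{it:lowerRandom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almighty}]
Run Algorithm~\ref{alg:layers} with sampling probability $1-1/\sqrt3$. Summation by parts gives
\[
\sum_{u\in U_k}w_u\ge\sum_{\ell=1}^{k-1}(w_\ell-w_{\ell+1})\,|U_k\cap[\ell]|+w_k\,|U_k\cap[k]| .
\]
By Lemma~\ref{lem:count}, the right-hand side has expectation at least $W_k/(3\sqrt3)$. Theorem~\ref{thm:layers} and Lemma~\ref{lem:profile} now give the ratio $3\sqrt3$. The lower bound is Lemma~\ref{lem:lower}\ref{it:lowerAlmighty} with $n\to\infty$.
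\end{proof}

\section{The Exchange Algorithm and Its Analysis}\label{sec:exchange}

Algorithm~\ref{alg:exchange} maintains the selected set $A$ and a set $B\subseteq\OPT(S)$. Their union is always independent, because any circuit created by a selection is broken at once. The circuit can be found with one independence query per element of $B$. Apart from breaking ties, the algorithm is deterministic.

\begin{algorithm}[ht]
\caption{The exchange algorithm}\label{alg:exchange}
$A\gets\emptyset$ and $B\gets\OPT(S)$\;
\For{each arriving element $e$}{
  \eIf{$(A\cup B)+e\in\I$}{
    add $e$ to $A$ (a \emph{free} selection)\;
  }{
    let $C$ be the unique circuit in $(A\cup B)+e$\;
    \If{$C\cap B\ne\emptyset$}{
      let $f$ be the lightest element of $C\cap B$, called the \emph{partner} of $e$\;
      \lIf{$e$ is heavier than $f$}{add $e$ to $A$ and remove $f$ from $B$ ($e$ \emph{evicts} $f$)}
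    }
  }
}
\Return $A$\;
\end{algorithm}

Note that the weight of $e$ plays no role in deciding whether $e$ is selected freely, or which element is its partner. We begin with a statement that involves no randomness.

\begin{lemma}\label{lem:evict}
For every sample, weight assignment, and arrival order, there are exactly $r(N)-r(S)$ free selections, and every element of $\OPT(S)\setminus\OPT(N)$ is evicted.
\end{lemma}
\begin{proof}
Fix $m\in\{0,\dots,n\}$. We claim that the set $F_m\coloneqq\spn(A\cup(B\cap H_m))$ always contains all elements of $H_m$ that have been sampled or processed. This is true initially, since $\OPT(S)\cap H_m$ spans $S\cap H_m$.

The set $F_m$ could only shrink when some $f\in H_m$ is evicted. In that case $C\cap B\subseteq H_m$, because $f$ is the lightest element of $C\cap B$. After the exchange we therefore have $C-f\subseteq A\cup(B\cap H_m)$, and $f$ is still spanned. So $F_m$ never shrinks.

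Now let $e\in H_m$ arrive. If $e$ is selected, it belongs to $F_m$. If it is rejected, then all elements of $C\cap B$, if any, are heavier than $e$. Thus $C-e\subseteq A\cup(B\cap H_m)$, and again $e\in F_m$. This proves the claim.

Consider the end of the run. The claim for $m=n$ shows that $|A\cup B|=r(N)$. This cardinality starts at $r(S)$, grows by one with each free selection, and is otherwise constant, which gives the first statement. Next, let $e_{m+1}\in\OPT(S)\setminus\OPT(N)$. Then $e_{m+1}\in\spn(H_m)\subseteq F_m$, while $e_{m+1}\notin A\cup(B\cap H_m)$. As $A\cup B$ is independent, $e_{m+1}$ is no longer in $B$.
\end{proof}

The adversary can influence which element performs a given eviction. The following folklore fact will show that it cannot influence the expected weight of that element.

\begin{lemma}\label{lem:cards}
Let $m$ items be numbered by a uniformly random bijection to $[m]$. All items are uncovered, one at a time, and exactly one of them is marked just before it is uncovered. Suppose that the choice of the next item and the decision to mark it depend only on the numbers uncovered earlier. Then the number of the marked item is uniform on $[m]$.
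\end{lemma}
\begin{proof}
The numbers $X_1,\dots,X_m$, listed in the order in which they are uncovered, form a uniformly random permutation. Let $\tau$ be the position of the marked item. The event $\{\tau=t\}$ is determined by $X_1,\dots,X_{t-1}$, and given these, $X_t$ and $X_m$ have the same distribution. Hence $\Pr[X_\tau=i]=\sum_t\Pr[\tau=t,\ X_m=i]=1/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exchange}]
For $m\in[n-1]$, let $\mathcal{E}_m$ be the event that $e_{m+1}\in\OPT(S)\setminus\OPT(N)$. Condition on $S$ and on $e_{m+1},\dots,e_n$. This fixes the set $H_m$, and hence determines whether $\mathcal{E}_m$ occurs. Suppose it does.

The only remaining randomness is the uniformly random bijection from $H_m$ to the indices $[m]$. We uncover $S\cap H_m$ first, in a fixed order, and then the rest of $H_m$ in order of arrival. At any moment, the uncovered indices determine the sets $A$ and $B$, the adversary's next element, and the partner of that element. We mark an element of $H_m$ if it is about to arrive and its partner is $e_{m+1}$. As $H_m$ is the set of elements heavier than $e_{m+1}$, an element is marked if and only if it evicts $e_{m+1}$. By Lemma~\ref{lem:evict}, exactly one element is marked, for every bijection. Lemma~\ref{lem:cards} shows that the element evicting $e_{m+1}$ has conditional expected weight $W_m/m$.

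For the free selections, condition only on $S$ and fix $i\in[r(N)-r(S)]$. By Lemma~\ref{lem:evict}, an $i$-th free selection always takes place. Marking it and applying Lemma~\ref{lem:cards} to $N$ shows that its conditional expected weight is $W_n/n$.

A selected element is either free or evicts exactly one element, so no weight is counted twice in
\begin{equation}\label{eq:credit}
\E[w(A)]\ge\sum_{m=1}^{n-1}\Pr[\mathcal{E}_m]\,\frac{W_m}{m}+\E[r(N)-r(S)]\,\frac{W_n}{n}.
\end{equation}
We now express the right-hand side through the profile. The event $\mathcal{E}_m$ says that $m+1\in J$ and $e_{m+1}\in\spn(H_m)\setminus\spn(S\cap H_m)$. Conditioning on $J$ and applying~\eqref{eq:span} to $I=J\cap[m]$ and to $I=[m]$, we obtain
\[
\Pr[\mathcal{E}_m]=\sum_{k\le m}\delta_k\Pr\big[m+1\in J,\ |J\cap[m]|<k\big].
\]
Since $S$ is distributed like $H_s$, Lemma~\ref{lem:profile} also gives $\E[r(N)-r(S)]=\sum_k\delta_k(k-s)^+$. We substitute both expressions into~\eqref{eq:credit}. As $W_m\ge W_k$ for $m\ge k$, the coefficient of $\delta_k$ is at least $W_k\Phi_k(s)$.
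\end{proof}

\section{The Layered Algorithm and Its Analysis}\label{sec:layers}

For $0\le a\le s$, let $S_a$ be the set of the $a$ heaviest sampled elements. Algorithm~\ref{alg:layers} cuts the matroid into layers along a random selection of the sets $\spn(S_a)$. Such spans were used before by Jaillet, Soto, and Zenklusen~\cite{JSZ13}, and greedy selection in the resulting minors by Feldman, Svensson, and Zenklusen~\cite{FSZ18}. The constant in Theorem~\ref{thm:almighty} comes from our choice of the cuts and of the thresholds.

\begin{algorithm}[ht]
\caption{The layered algorithm}\label{alg:layers}
Put each $a\in\{0,\dots,s\}$ into $\Gamma$ independently with probability $1/(a+1)$\;
\For{$a\in\Gamma$}{
  let $a'$ be the next larger element of $\Gamma$, or $a'=\infty$ if there is none\;
  $N_a\gets\spn(S_{a'})\setminus\spn(S_a)$, where $S_\infty\coloneqq N$, and $A_a\gets\emptyset$\;
}
\For{each arriving element $e$ that is not a loop}{
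  let $a\in\Gamma$ be such that $e\in N_a$\;
  call $e$ \emph{active} if at most $a$ sampled elements are heavier than $e$\;
  \lIf{$e$ is active and $e\notin\spn(S_a\cup A_a)$}{add $e$ to $A_a$}
}
\Return $A\coloneqq\bigcup_{a\in\Gamma}A_a$\;
\end{algorithm}

The layers $N_a$ are only defined implicitly. The layer of an arriving element $e$ is found by querying subsets of $S+e$.

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Each $A_a$ is independent in the contraction $\M/S_a$, and $A_b\subseteq\spn(S_a)$ for $b<a$. Hence $A$ is independent.

Condition on $J$ and $\Gamma$; the ordering $e_1,\dots,e_n$ is still uniformly random. For $a\in\Gamma$ and $u\in[\theta_a-1]\setminus J$, let
\[
Z(a,u)\coloneqq\{e_i\colon u<i<\theta_a,\ i\notin J\}.
\]
Call the pair $(a,u)$ \emph{safe} if $e_u\in\spn(S_{a'})$ and $e_u\notin\spn(S_a\cup Z(a,u))$. This does not depend on the arrival order.

If $(a,u)$ is safe, then $e_u$ is an active element of $N_a$. All lighter active elements of $N_a$ lie in $Z(a,u)$, so they do not span $e_u$ in $\M/S_a$. Therefore $e_u$ belongs to the \emph{minimum} weight basis, in $\M/S_a$, of the active elements of $N_a$, as found by the greedy algorithm from light to heavy. In every arrival order, $A_a$ is a basis of the same set. Thus, in every order,
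\begin{equation}\label{eq:safe}
w(A)\ge\sum_{(a,u)\text{ safe}}w_u .
\end{equation}

Let $z\coloneqq|Z(a,u)|$, which is determined by $J$. The probability that $(a,u)$ is safe is at least
\[
\Big(\Pr\big[e_u\notin\spn(S_a\cup Z(a,u))\big]-\Pr\big[e_u\notin\spn(S_{a'})\big]\Big)^+=\sum_{k\colon a+z<k\le a'}\delta_k ,
\]
where we use~\eqref{eq:span}, and the second probability is zero if $a'=\infty$. The condition $a+z<k\le a'$ says precisely that $a$ is the largest element of $\Gamma$ below $k$ and that $u\in U(a,k)$. Denote the largest element of $\Gamma$ below $k$ by $a_k$; it exists since $0\in\Gamma$. The right-hand side of~\eqref{eq:safe} then has conditional expectation at least $\sum_k\delta_k\sum_{u\in U(a_k,k)}w_u$.

It remains to average over $\Gamma$ and $J$. With $K\coloneqq\min\{k,s+1\}$, every $a\in\{0,\dots,K-1\}$ satisfies
\[
\Pr[a_k=a\mid J]=\frac1{a+1}\prod_{b=a+1}^{K-1}\frac{b}{b+1}=\frac1K .
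\]
So $U(a_k,k)$ is distributed like $U_k$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Both parts of Lemma~\ref{lem:lower} rest on known ideas, and we include the proofs for completeness. The first uses a Ramsey argument, as in~\cite{MSM85,CDFS19}. The second is a version, for expected weight, of the bound of Correa, Cristi, Feuilloley, Oosterwijk, and Tsigonias-Dimitriadis~\cite{CCFOT21} for the secretary problem with a sample.

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Fix an algorithm and a number $R>1$.

\ref{it:lowerRandom} The algorithm sees the weights in uniformly random order, with any sample coming first. The names of the elements are independent of this sequence and can be counted among its random bits. Let $\varphi_t(x_1,\dots,x_t)$ be the probability that it selects the $t$-th element when the first $t$ weights are $x_1,\dots,x_t$. Fix $\varepsilon>0$ and put $\bar\varphi_t\coloneqq\varepsilon\lfloor\varphi_t/\varepsilon\rfloor$.

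Color each $t$-element subset of $\{R,R^2,\dots\}$ by the list of values of $\bar\varphi_t$ on its $t!$ orderings. By Ramsey's theorem, applied for $t=1,\dots,n$, there is an infinite subset on which every $\bar\varphi_t$ depends only on the relative order of its arguments. Choose the $n$ weights from this subset. Since $\sum_t\bar\varphi_t\le1$ along every sequence, the $\bar\varphi_t$ are the selection probabilities of an ordinal stopping rule. No ordinal rule finds the maximum with probability above $c_n$~\cite{Lin61,Dyn63}. So the algorithm finds it with probability at most $c_n+\varepsilon$, and its expected weight is at most $(c_n+\varepsilon+1/R)w_1$. Now let $\varepsilon\to0$ and $R\to\infty$.

\ref{it:lowerAlmighty} Label the elements by $1,\dots,n$ uniformly at random. In instance $j\in[n]$, label $i$ has weight $R^i$ if $i\le j$ and weight $R^{-i}$ otherwise. The adversary presents $N\setminus S$ by increasing label. We say that the algorithm \emph{wins} instance $j$ if it selects label $j$.

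Fix the labels, the sample, and the random bits of the algorithm. A \emph{run} is a maximal nonempty interval of unsampled labels. If $j<j'$ lie in one run, then instances $j$ and $j'$ look the same up to and including the arrival of label $j$, so the algorithm cannot win both. Hence it wins at most one instance per run. A sample of size $s$ leaves $s+1$ gaps, each of which is nonempty with probability $(n-s)/n$. So the expected number of runs is at most $\max_s(s+1)(n-s)/n\le(n+1)^2/(4n)$. Some instance is therefore won with probability at most $\frac14(1+\frac1n)^2$. Every other outcome yields at most a $1/R$ fraction of the optimum, and we let $R\to\infty$.
\end{proof}

The proof of part~\ref{it:lowerAlmighty} works equally well with a fixed labeling. It thus gives the lower bound of $4$ for adversarial weights mentioned in Section~\ref{sec:intro}.

\appendix
\section{Omitted Proofs from Section~\ref{sec:outline}}\label{sec:omitted}

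\begin{proof}[Proof of Lemma~\ref{lem:phi}]
We have $\Phi_k(0)=k/n$, so let $s\ge1$. For $m,t\in[n-1]$, let $h(m,t)$ be the probability that two independent uniformly random subsets of $[n-1]$, of sizes $m$ and $t$, have exactly $k$ common elements. Clearly $h(m,t)=h(t,m)$.

Draw $n-1$ items, $m$ of which are red, in uniformly random order. The $k$-th red item appears in draw $t$ if and only if the first $t$ draws contain exactly $k$ red items and the last of these draws is red. This has probability $\frac kt h(m,t)$. Summing over $t$ gives $1$ if $m\ge k$, and $0$ otherwise. By the symmetry of $h$, and since $h(m,t)=0$ for $m<k$, we conclude that
\begin{equation}\label{eq:hyper}
\sum_{m=k}^{n-1}\frac km\,h(m,t)=\begin{cases}1&\text{if }t\ge k,\\0&\text{otherwise.}\end{cases}
\end{equation}

The event $m+1\in J$ has probability $s/n$. Given this event, the rest of $J$ is distributed like the first $s-1$ draws from $[n]\setminus\{m+1\}$, in which we color $[m]$ red. For $m\ge k$, we have $|J\cap[m]|<k$ if and only if the $k$-th red item appears in a draw $t\ge s$. With~\eqref{eq:hyper}, this gives
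\[
\Phi_k(s)=\frac sn\sum_{m=k}^{n-1}\frac1m\sum_{t=s}^{n-1}\frac kt\,h(m,t)+\frac{(k-s)^+}{n}
=\frac sn\sum_{t=\max\{s,k\}}^{n-1}\frac1t+\frac{(k-s)^+}{n}.
\]
For $k\le s$, this equals $c_n(s)$. For $k>s$, it arises from $c_n(s)$ by replacing the $k-s$ terms $\frac{s}{nt}$ with $s\le t<k$ by $\frac1n$, which is no smaller.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $q\coloneqq1-p=1/\sqrt3$, so that the claimed bound is $q\ell/3$. For $n=1$ the expectation equals $q$, so assume $n\ge2$. For $\theta\in[n+1]$ define
\[
L(\theta)\coloneqq\big|[\min\{\theta-1,\ell\}]\setminus J\big|
\qquad\text{and}\qquad
g(\theta)\coloneqq L(\theta)-(\theta-1-k)^+ .
\]
The set $[\theta_a-1]\setminus J$ has $\theta_a-1-a$ elements. For $a<k$, we obtain $U(a,k)$ from it by deleting the $(\theta_a-1-k)^+$ smallest ones, so $|U(a,k)\cap[\ell]|=g(\theta_a)^+$. For $a\ge k$ we have $L(\theta_a)\le\theta_a-1-k$, so $g(\theta_a)^+=0$. Therefore
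\begin{equation}\label{eq:count}
\E\big[|U_k\cap[\ell]|\ \big|\ J\big]=\frac1{\min\{k,|J|+1\}}\sum_{\theta\in J\cup\{n+1\}}g(\theta)^+ .
\end{equation}
Let $d\coloneqq n-k$. Depending on $d$, we bound the denominator by $k$ or by $|J|+1$.

\medskip\noindent\emph{Case 1: $d\ge q\ell$.}
Let $y\coloneqq q\ell$ and $m\coloneqq\lceil y\rceil$, so $k+m\le n$. In~\eqref{eq:count} we replace the denominator by $k$, keep only the terms with $\theta\le k+m$, and use $g^+\ge g$. For fixed $\theta\in[n]$, the event $\theta\in J$ is independent of $g(\theta)$. Hence
\[
\E\big[|U_k\cap[\ell]|\big]\ge\frac pk\sum_{\theta=1}^{k+m}\E[g(\theta)]
=\frac pk\bigg(q\sum_{u=1}^{\ell}(k-u)+\sum_{i=0}^{m-1}(y-i)\bigg).
\]
The last sum equals $\frac12y(y+1)+\frac12(m-y)(y-m+1)$, which is at least $\frac12y(y+1)$. So the right-hand side is at least
\[
pq\ell\Big(1-\frac{\ell+1}{2k}+\frac{q\ell+1}{2k}\Big)=pq\ell\Big(1-\frac{p\ell}{2k}\Big)\ge q\ell\cdot p\Big(1-\frac p2\Big)=q\ell\cdot\frac{1-q^2}{2}=\frac{q\ell}{3}.
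\]

\noindent\emph{Case 2: $d<q\ell$.}
Let $\Theta$ be a uniformly random element of $J\cup\{n+1\}$. By~\eqref{eq:count}, it suffices to show $\E[g(\Theta)]\ge q\ell/3$. Put
\[
\beta\coloneqq\Pr[\Theta\le n]=\E\Big[\frac{|J|}{|J|+1}\Big].
\]
Conditioning on $u\notin J$ makes $|J|$ stochastically smaller. By symmetry among the other indices, we get $\Pr[\Theta<u\mid u\notin J]\le\beta\frac{u-1}{n-1}$, and so
\[
\E[L(\Theta)]=\sum_{u=1}^{\ell}\Pr[u\notin J,\ \Theta>u]\ge q\ell\Big(1-\beta\,\frac{\ell-1}{2(n-1)}\Big).
\]
If $d=0$, then $g=L$, and this bound is at least $q\ell/2$. Let $d\ge1$. As $\Pr[\Theta=i]=\beta/n$ for all $i\in[n]$,
\[
\E\big[(\Theta-1-k)^+\big]=\frac\beta n\cdot\frac{d(d-1)}2+(1-\beta)d\le q\ell\Big(\beta\,\frac{d-1}{2(n-1)}+1-\beta\Big).
\]
Subtracting and using $\ell+d\le n$, we find
\[
\E[g(\Theta)]\ge q\ell\,\beta\Big(1-\frac{\ell+d-2}{2(n-1)}\Big)\ge q\ell\cdot\frac{\beta n}{2(n-1)} .
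\]
Let $X$ be binomial with parameters $n-1$ and $p$. Jensen's inequality and $p>8/19$ give
\[
\beta=np\,\E\Big[\frac1{X+2}\Big]\ge\frac{np}{(n-1)p+2}\ge\frac{4n}{4n+15}.
\]
It remains to check that $\frac{2n^2}{(4n+15)(n-1)}\ge\frac13$. This is equivalent to $(2n-5)(n-3)\ge0$, which holds for every integer $n$.
\end{proof}

\end{document}
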